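\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tC}{\widetilde{\mathcal{C}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Mean number of limit cycles of a rotated polynomial vector field:
the exponent two for nests, and a cubic bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Turn all the vectors of a planar polynomial vector field of degree $d$ through
the same random angle. We show that the largest possible mean number of limit
cycles surrounding a given point is $d^2$, up to logarithmic factors. The same
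is true of the total number of limit cycles if there are $O(d)$ singular points,
and in all cases the total is $O(d^3\log^6d)$ on average. The bounds do not
depend on the coefficients. The proof combines holomorphic motions (which give
the exponents) with thalwegs of semialgebraic functions (which give uniformity).
\end{abstract}

\section{Introduction}

The second part of Hilbert's sixteenth problem asks how many limit cycles a
planar polynomial vector field of degree $d$ can have. Smale \cite{Sm} asked for
a bound polynomial in $d$, and Lloyd \cite{Ll} suggested the order $d^3$.
Christopher and Lloyd \cite{CL} constructed fields with a number of limit cycles
of order $d^2\log d$, by means of successive small perturbations.
\par\medskip

One may ask the same question on average. Brudnyi \cite{Br} estimated the mean
number of small limit cycles near a randomly perturbed centre. Lundberg
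\cite{Lu} obtained a power-law lower bound for the Kostlan--Shub--Smale
ensemble, and random perturbations of a centre are studied further in
\cite{Lu,KLN}. These results concern particular distributions, and the upper
bounds are local or perturbative.
\par\medskip

Here we keep an arbitrary field $X$ of degree at most $d$, where $d\ge3$, and
average over a single parameter. Let $X_\theta$ be obtained by turning every
vector of $X$ through the angle $\theta$, and let $N(X_\theta)$ be its number of
nonconstant periodic orbits in the whole plane. For almost every $\theta$ these
are all limit cycles. If the components of $X$ are coprime and $X$ has $n$ real
zeros, we prove that
\[
 \frac1\pi\int_0^\pi N(X_\theta)\,d\theta\le C\,(d^2\log^4d+n\,d\log^6d),
\]
with $C$ absolute (Theorem \ref{main}). Since $n\le d^2$, Lloyd's order holds on
average, up to logarithms, in every rotated family. It therefore holds for every
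distribution invariant under these rotations. For the cycles which surround a
given point the bound is $Cd^2\log^4d$, whatever $n$ may be (Theorem
\ref{nest}). An example with one zero has mean at least $cd^2$ (Proposition
\ref{lower}). So the optimal exponent is $2$ for nested cycles, and for all
cycles if $n=O(d)$. For larger $n$ we do not determine it, and we obtain no
bound for an individual angle.
\par\medskip

Section 2 treats the cycles around one point. By Duff's theory \cite{Du}, the
angle $\theta$ is a function on the union of all periodic orbits, and the mean
is controlled by the variation of this function along rays. A count of
Cauchy--Crofton type gives $O(d)$ for each scale, but the number of scales is
not bounded in terms of $d$. We therefore differentiate $\theta$ along auxiliary
curves on which the direction of $X$ varies slowly. The extension theorem of
Bers and Royden \cite{BR} provides such curves with only logarithmic losses in
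$d$, however thin the regions in which $X$ turns. The resulting estimate just
fails to be summable over the scales. A second family of curves, made with the
reparametrization of Yomdin and Gromov \cite{Yo,Gr}, loses a power of $d$ but is
summable. It is controlled along a semialgebraic curve of extremal points, as
gradient trajectories are controlled along the thalweg by D'Acunto and Kurdyka
\cite{DK}. At each scale we keep the better estimate.
\par\medskip

Section 3 passes from one point to all the zeros, and Section 4 lists what is
left open.

\section{Limit cycles around one point}

Write $X=(P,Q)$. Division by a common factor destroys no periodic orbit, so we
assume that $P$ and $Q$ are coprime. We put $L=\log d$. The symbols $\lesssim$,
$\asymp$, $O(\cdot)$, $c$ and $C$ refer to absolute positive constants.

Let $\alpha$ be the angle of $X$. On any line, all but finitely many directions
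are taken at most $d$ times by $X$. Hence
\begin{equation}\label{line}
 \int_{\text{line}}|d\alpha|\le\pi d .
\end{equation}
Fix $p\in\R^2$ and use the conformal coordinates $(t,\varphi)$ given by
\begin{equation}\label{polar}
 (x,y)=p+e^t(\cos\varphi,\sin\varphi).
\end{equation}
In these coordinates the angle of $X$ is $\psi=\alpha-\varphi$. Unless stated
otherwise, lengths and gradients refer to $dt^2+d\varphi^2$. We lift objects
freely from the cylinder to the $(t,\varphi)$-plane.

\subsection{Duff's rotated fields: the angle as a function}

We recall two facts from \cite{Du}. If $\theta\ne\theta'$ modulo $\pi$, a
periodic orbit of $X_\theta$ is a closed transversal to $X_{\theta'}$, so it
meets no periodic orbit of $X_{\theta'}$. Moreover the $\theta$-derivative of
the return map at a periodic orbit is not zero, being an integral of $|X|^2$
against a weight of constant sign. By the implicit function theorem, the union
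of all periodic orbits of all the $X_\theta$ is open, and the parameter defines
on it an analytic function $\Theta$ with values in $\R/\pi\Z$.

A \emph{cycle} will be a periodic orbit on which $\nabla\Theta\ne0$. By Sard's
theorem, for almost every $\theta$ all periodic orbits of $X_\theta$ are cycles,
and so are isolated. The \emph{mass} of a family of cycles is the integral over
$\theta\in[0,\pi)$ of the number of its members which belong to $X_\theta$. We
set $\nabla\Theta=0$ outside the union of the cycles. For $j\in\Z$ put
\[
 M_j=\int_j^{j+1}\!\!\int_0^{2\pi}|\Theta_t|\,d\varphi\,dt,\qquad
 V_j=\int_{j-1}^{j+2}\!\!\int_0^{2\pi}|\psi_t|\,d\varphi\,dt .
\]
By (\ref{line}) we have $\sum_jV_j\lesssim d$. A cycle surrounding $p$ satisfies
$\oint|d\varphi|\ge2\pi$. The coarea formula thus shows that, for an interval
$I$ of integers, the cycles surrounding $p$ on which
$t\in\bigcup_{j\in I}[j,j+1]$ have mass at most
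\begin{equation}\label{mass}
 \frac1{2\pi}\sum_{j\in I}M_j .
\end{equation}

Let $e$ be the unit tangent to the cycles and $e^\perp$ its rotation by $\pi/2$.
Orient the cycles so that $\nabla\Theta=\lambda e^\perp$ with $\lambda>0$. A
prime denotes the derivative with respect to arc length $s$. We have $e\Theta=0$,
and the angle of $e$ is $\psi+\Theta$ modulo $\pi$. So every $C^1$ vector field
$Y$ satisfies
\begin{equation}\label{bracket}
 (Y\Theta)'=[e,Y]\Theta
 =\lambda\big(\langle Y',e^\perp\rangle-Y\psi-Y\Theta\big).
\end{equation}

\begin{lemma}\label{weight}
If $\chi\ge0$ is continuous, compactly supported and in $W^{1,1}$, then
\[
 \iint\chi\,|\nabla\Theta|\le\iint\big(|\nabla\chi|+\chi\,|\nabla\psi|\big).
\]
The same holds in the coordinates $(x,y)$, with $\alpha$ in place of $\psi$.
\end{lemma}

\begin{proof}
With $Y=e^\perp$, (\ref{bracket}) gives $(1/\lambda)'=1+(e^\perp\psi)/\lambda$.
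For smooth $\chi$, integration by parts around a cycle yields
\[
 \oint\chi\,ds\le\oint\big(|\nabla\chi|+\chi|\nabla\psi|\big)\,\frac{ds}\lambda .
\]
Sum over the cycles, integrate in $\theta$ and apply the coarea formula. The
general case follows by mollification and Fatou's lemma, since $\nabla\psi$ is
locally integrable by (\ref{line}). For a function on the $(t,\varphi)$-plane,
apply this to the sum of its translates.
\end{proof}

By a \emph{frame} over an interval $J$ we mean a locally finite family of
adjacent \emph{bands} $\{(t,\Phi(t,\sigma)):t\in J,\ 0<\sigma<1\}$, separated by
graphs of $C^1$ functions of $t$. We require that each $\Phi$ be $C^2$, that
$A=|\partial_\sigma\Phi|>0$, and that $v=\partial_t\Phi$ extend continuously to
the separating graphs and be equal to their slope. The curves
$\sigma=\text{const}$ are the \emph{leaves}. Regard $v$ as a function of
$(t,\varphi)$ and put
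\[
 Y=\partial_t+v\,\partial_\varphi,\qquad q=Y\Theta,\qquad
 g=\langle Y,e^\perp\rangle .
\]
Thus $Y$ is differentiation in $t$ at fixed $\sigma$, $v_\varphi=(YA)/A$ and
$q=\lambda g$. Along a cycle, $|g|\,ds=A\,|d\sigma|$.

\begin{lemma}\label{frame}
Consider a frame with $|v|\lesssim1$ and $|Yv|+|Y\psi|\le\varepsilon$, where
$\varepsilon>0$.
\begin{itemize}
\item[(i)] Suppose that $|q|\ge2\varepsilon$ on an arc $0\le s\le\ell$ of a
lifted cycle, contained in the frame. Then
\[
 |q(\ell)|\le E+\min\Big(|q(0)|,\frac4G\Big),\qquad
 E=\sum\sup\frac{(YA)^2}A,\qquad G=\int_0^\ell\frac{ds}{|g|},
\]
where the sum is over the bands met by the arc.
\item[(ii)] If $K$ is a square of side $b$ whose double $2K$ lies in the frame,
then
\[
 \iint_K|\Theta_t|\lesssim\iint_K|q|
 +\iint_{2K}\Big(|\psi_t|+\varepsilon+\frac{|v|}b+|v_\varphi|\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $g\ne0$, the arc crosses the leaves monotonically and meets each band
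at most once. Hence $\int v_\varphi^2|g|\,ds\le E$. Write $e=(e_1,e_2)$. Then
$\langle Y',e^\perp\rangle=e_1v'$ and $v'=e_1Yv-gv_\varphi$, so (\ref{bracket})
becomes
\[
 q'=\lambda\,(e_1^2\,Yv-Y\psi-q)-e_1v_\varphi q .
\]
As $\lambda=|q|/|g|$, inside each band we obtain
\[
 |q|'\le-\frac{q^2}{2|g|}+|v_\varphi||q|\le-\frac{q^2}{4|g|}+v_\varphi^2|g| .
\]
The continuous function $u(s)=|q(s)|-\int_0^sv_\varphi^2|g|$ is therefore
nonincreasing. If $u(\ell)>0$, then $(1/u)'\ge1/(4|g|)$ along the arc, whence
$u(\ell)\le4/G$.

(ii) We have $|\Theta_t|\le|q|+|v||\nabla\Theta|$. Apply Lemma \ref{weight} to
$|v|$ times a cutoff function. Then use
$|\nabla v|\lesssim\varepsilon+|v_\varphi|$ and
$|v\psi_\varphi|\le|\psi_t|+\varepsilon$.
\end{proof}

\subsection{The motions of Bers and Royden: frames with logarithmic losses}

Let $\cC\subset\C^2$ be the reduced curve defined by $(P^2+Q^2)(P^2+4Q^2)=0$. Its
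degree is at most $4d$. Its real points are the zeros of $X$, and they are
singular points of $\cC$ because $P+iQ$ and $P-iQ$ are coprime. Off $\cC$ the
function $(P+iQ)/(P-iQ)$ is holomorphic and omits $0$ and $3$; at real points it
equals $e^{2i\alpha}$. Landau's theorem gives the following principle.
\begin{itemize}
\item[(L)] Along a holomorphic disc of radius $\tau$ which avoids $\cC$ and whose
centre is a real point, the derivative of $\alpha$ at the centre is $O(1/\tau)$.
\end{itemize}

A holomorphic motion of a set $F\subset\C$ over a disc is a family of injections
$h_t:F\to\C$ which depends holomorphically on $t$ and is the identity at the
centre. Our sets $F$ are infinite, and we keep $\infty$ fixed. We use Theorem 3
of \cite{BR}.
\begin{itemize}
\item[(BR)] Over the concentric disc of one third the radius, a holomorphic
motion of $F$ has a unique extension to a holomorphic motion of $\C$ whose
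Beltrami coefficient is harmonic outside the closure of $F$.
\end{itemize}
By uniqueness, the extension commutes with complex conjugation in both variables
if the given motion does.

Let $\mu$ be the measure on $\cC$ obtained by pulling back the spherical area by
the Gauss map and adding a unit mass at each singular point. B\'ezout's theorem
gives $\mu(\cC)\lesssim d^2$. This measure does not depend on $p$, which will
matter in Section 3. Put
\[
 \mu_j=\mu\{w\in\C^2: e^{j-5}\le|w-p|\le e^{j+5}\}.
\]
The next lemma is a simple case of the argument of Choi and Schoen \cite{CS}.

\begin{lemma}\label{curv}
There is $\varepsilon_0>0$ such that, if an open ball of radius $r$ has measure
at most $\varepsilon_0$, then $\cC$ is smooth in it and has curvature
$\kappa\lesssim1/r$ in the concentric ball of radius $r/2$.
\end{lemma}

\begin{proof}
Smoothness holds if $\varepsilon_0<1$. Let $B$ be the concentric closed ball of
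radius $3r/4$, and let $w$ maximize $\kappa(w)\dist(w,\partial B)$ on
$\cC\cap B$. Suppose the maximum exceeds $2$, and rescale so that $\kappa(w)=1$.
Then $\kappa\le2$ within distance $1$ of $w$. So $\cC$ contains the graph of a
holomorphic function $f$ over a disc of absolute radius in its tangent line,
with $|f'|\le1$ and $|f''(0)|\asymp1$. The mean value inequality for $|f''|^2$
bounds the measure of this graph from below. This is impossible for small
$\varepsilon_0$.
\end{proof}

Let $\tC$ be the preimage of $\cC$ under (\ref{polar}), with $t,\varphi$
complex. On unit balls contained in $\{|\im\varphi|\le3\}$, the map
(\ref{polar}) is injective and, up to a homothety, belongs to a compact family of
local biholomorphisms. So Lemma \ref{curv} applies to $\tC$ there, with $\mu$
pulled back.

Given $\tau>0$, put $\rho=\min(\tau,1)$. For a real point $(t_0,\varphi_0)$ set
\[
 D=\{|t-t_0|<\tau\},\qquad
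 \Omega=\{|\re\varphi-\varphi_0|<\tau,\ |\im\varphi|<\rho\}.
\]
A \emph{sheet} is the graph of a holomorphic function $\zeta:D\to\C$ with
$|\im\zeta|\le3\rho$, contained in the smooth part of $\tC$. Distinct sheets are
disjoint. We call the point \emph{$\tau$-flat} if the sheets cover
$\tC\cap(D\times\Omega)$.

\begin{lemma}\label{flat}
The square $K$ of side $c\rho/L$ centred at a $\tau$-flat point satisfies
\begin{equation}\label{local}
 \iint_K|\Theta_t|\lesssim\iint_{2K}\Big(|\psi_t|+\frac{L^3}\tau\Big).
\end{equation}
\end{lemma}

\begin{proof}
The points $\zeta(t_0)$ are not real, and there are $O(d)$ of them in any unit
disc. Let $F$ be the union of these points and of $\{|\im\varphi|\ge4\rho\}$.
Move the points along their sheets, keep the rest of $F$ fixed, and extend this
motion by (BR). For real $t$, the map $h_t$ is increasing on $\R$. For real $a$
we have $|\im h_t(a)|<4\rho$. Hence, on the disc $|t-t_0|\le\tau/6$,
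\begin{equation}\label{speed}
 |\partial_th_t(a)|\lesssim\rho/\tau,\qquad
 |\partial_t^2h_t(a)|\lesssim\rho/\tau^2 .
\end{equation}

Start from $a_0=\varphi_0-\tau/2$, put $a_{i+1}=a_i+c_1\dist(a_i,F)$, and stop
on passing $\varphi_0+\tau/2$. Here $c_1$ is a small absolute constant. Define
\[
 A_i(t)=h_t(a_{i+1})-h_t(a_i),\qquad \Phi_i(t,\sigma)=h_t(a_i)+\sigma A_i(t).
\]
For $z\in F$, the function $A_i(t)/(h_t(z)-h_t(a_i))$ omits $0$ and $1$, and its
modulus at $t_0$ is at most $c_1$. The hyperbolic metric of
$\C\setminus\{0,1\}$ is complete. So, by the Schwarz lemma, this modulus is at
most $1/2$ for $|t-t_0|\le\tau/6$ if $c_1$ is small. It follows that
$|A_i|\lesssim\rho$ and that the complex leaves $t\mapsto\Phi_i(t,\sigma)$ avoid
all sheets. By (\ref{speed}) they stay in $\Omega$ for $|t-t_0|\le c\tau$, and so
avoid $\tC$ there. By (L) and (\ref{speed}), over a smaller real interval the
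$\Phi_i$ form a frame with
\[
 |v|\lesssim\rho/\tau,\qquad |Yv|+|Y\psi|\le\varepsilon=C/\tau .
\]

Choose $C$ so that the harmonic functions $\log(C\rho/|A_i|)$ are at least $1$,
and let $l_i$ be their values at $t_0$. Harnack's inequality gives
$|\partial_tA_i|\lesssim l_i|A_i|/\tau$ for $|t-t_0|\le\tau/12$. We restrict the
frame to $|t-t_0|<3\ell$, with $\ell=c\tau/L$. Then
$A_i(t)\lesssim\rho\,e^{-l_i+l_i/(2L)}$.

An interval of length $\rho$ contains $O(\min(e^m,d))$ points $a_i$ with
$m\le l_i<m+1$. Indeed these points are separated by $c\rho e^{-m}$ and, unless
$m=O(1)$, each is within $C\rho e^{-m}$ of some $\zeta(t_0)$. Summing over the
$a_i$ in such an interval, we find for $k=1,2$
\begin{equation}\label{bands}
 \sum_i l_i^k\sup A_i\lesssim
 \rho\sum_{m\ge1}m^k\min(1,de^{-m})\,e^{m/(2L)}\lesssim\rho L^{k+1}.
\end{equation}
The whole frame involves $O(\tau/\rho)$ such intervals, so $E\lesssim L^3/\tau$
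for every arc in Lemma \ref{frame}(i).

From a point of $K$ at which $|q|>2\varepsilon$, follow the cycle backwards until
$|q|=2\varepsilon$ or the length reaches $\ell$. This arc stays in the frame, and
in the second case $G\gtrsim\ell$. Hence $|q|\lesssim L^3/\tau$ on $K$. Finally,
(\ref{bands}) with $k=1$ shows that the mean of $|v_\varphi|$ over $2K$ is
$O(L^3/\tau)$. Now apply Lemma \ref{frame}(ii).
\end{proof}

We use this lemma first for small $\tau$, and then for large $\tau$.

\begin{lemma}\label{small}
For every $j$ we have $M_j\lesssim V_j+L^3(1+\mu_j)$.
\end{lemma}

\begin{proof}
For a real point $z$, let $r(z)$ be the supremum of the $r\le1$ for which the
complex ball $B(z,r)$ has measure at most $\varepsilon_0$. This function is
$1$-Lipschitz. By considering a maximal family of disjoint balls of radius
$\delta\le1$, we see that $\{r<\delta\}$ has area $O(\mu_j\delta^2)$ in the part
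$j-1\le t\le j+2$ of the cylinder. So the integral of $1/r$ over that part is
$O(1+\mu_j)$. It suffices to prove (\ref{local}) at every $z$ with $r(z)>0$, for
$\tau=\eta^2r(z)$ and a small absolute $\eta$. One then sums over a covering by
such squares whose doubles have bounded overlap.

By Lemma \ref{curv}, through each point of $\tC\cap B(z,3\tau)$ passes a graph of
slope $O(\eta)$ over a disc of radius $\eta r(z)$ in its tangent line. The
tangent lines at two such points make an angle $O(\eta)$. Otherwise, by
Rouch\'e's theorem, the two graphs would cross, producing a singular point. If
$|d\varphi/dt|\le1/2$ at all these points, then $z$ is $\tau$-flat and Lemma
\ref{flat} applies.

In the remaining case, $\tC\cap B(z,3\tau)$ is covered by disjoint graphs
$t=\xi(\varphi)$ over a disc of radius $3\tau$, with $|d\xi/d\varphi|\le3$. Apply
(BR) with $t$ and $\varphi$ exchanged, keeping fixed the complement of a
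$t$-disc of radius $30\tau$. Through each real point of $B(z,\tau)$ we obtain a
holomorphic graph of bounded slope, over a $\varphi$-disc of radius $c\tau$,
which avoids $\tC$. By (L), $|\nabla\psi|\lesssim|\psi_t|+1/\tau$ at that point.
Lemma \ref{weight}, applied to a cutoff function, now gives (\ref{local}).
\end{proof}

\begin{lemma}\label{large}
Fix an absolute constant $B\ge1$. For every finite interval $I$ of integers there
is a set $T\subset\R$ with $\#T\lesssim dL^2+\sum_{j\in I}\mu_j$ such that
\[
 M_j\lesssim V_j+L^3\Big(\frac1{\dist(j,T)}+d^{-B}\Big)
 \qquad\text{if } j\in I \text{ and }\dist(j,T)\ge100 .
\]
\end{lemma}

\begin{proof}
Let $J=\bigcup_{j\in I}[j,j+1]$, and consider the part of $\cC$ where
$\re t\in J$ and $|\im\varphi|\le3$. There $\varphi$ is defined modulo $\pi$. Let
$\nu$ be the pullback of area by $\varphi$. A generic line through $p$ meets
$\cC$ at most $4d$ times, so $\nu$ has total mass $O(d)$. For a small absolute
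$\varepsilon_1\le\varepsilon_0$, choose $T\subset J$ of the stated size,
containing the ends of $J$, so that the part over each component of
$J\setminus T$ has measure at most $\varepsilon_1$ for $\mu+L^2\nu$. Below we
always assume $\re t\in J$.

Where $\dist(\re t,T)\ge1$ and $|\im\varphi|\le2$, the curve $\tC$ is smooth with
bounded curvature. It also satisfies $|d\varphi/dt|\le1$ there, since otherwise
it would project onto a $\varphi$-disc of absolute radius. By Bloch's theorem, a
graph contained in this part of $\tC$, over a $t$-disc of radius $R$, satisfies
at its centre
\begin{equation}\label{bloch}
 |d\varphi/dt|\lesssim\sqrt{\varepsilon_1}/(LR).
\end{equation}

Put $\delta=1/(8BL)$. For $1\le2^k\le d^B$ we have $k\delta\le1/4$, and we claim
that $|d\varphi/dt|\le2^{-k}\delta$ on the part of $\tC$ in
\[
 U_k=\{\dist(\re t,T)\ge2^{k+1},\ |\im\varphi|\le3/2-k\delta\}.
\]
For $k=0$, use (\ref{bloch}) with $R=1/2$. If the claim holds for $k$, the curve
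through a point of $U_{k+1}$ continues as a graph over a disc of radius $2^k$
without leaving $U_k$. Then (\ref{bloch}) gives the claim for $k+1$, provided
$\varepsilon_1$ is small.

Let $\tau=2^k$ be the largest power of $2$ with $\tau\le d^B$ and
$4\tau\le\dist(j,T)-1$. The claim shows that every real point with
$j\le t\le j+1$ is $\tau$-flat. Apply Lemma \ref{flat}.
\end{proof}

\subsection{Semialgebraic frames: reparametrization and thalwegs}

In this subsection, ``semialgebraic'' refers to the variable $e^t$ rather than
$t$. This property is preserved by $\partial_t$. Each object below is obtained
from $P,Q$ by a bounded number of first-order definitions and cylindrical
decompositions, in a bounded number of variables. It is therefore described by
$d^{O(1)}$ polynomials of degree $d^{O(1)}$, and the decompositions have
$d^{O(1)}$ cells \cite[Chapter 11]{BPR}. We say that it has \emph{polynomial
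complexity}.

\begin{lemma}\label{thalweg}
Let $f(t,\sigma)$ be a $C^1$ semialgebraic function of polynomial complexity on
$J\times(0,1)$, with $|f|+|\partial_\sigma f|\lesssim1$. There is a set $S$ of
$d^{O(1)}$ reals such that
\[
 \sup_\sigma|\partial_tf(t,\sigma)|\le\dist(t,S)^{-11}
\]
whenever $t\in J$ and $\dist(t,S)$ exceeds a fixed power of $d$.
\end{lemma}

\begin{proof}
Choose a semialgebraic function $\sigma(t)$ at which $|\partial_tf|$ is at least
half of $\min(1,\sup_\sigma|\partial_tf|)$. Its graph serves as a thalweg. The
derivative of $f(t,\sigma(t))$ differs from $\partial_tf$ by $O(|d\sigma/dt|)$.
So it suffices to bound the derivative of a semialgebraic function $F(t)$ of
polynomial complexity with values in $[-1,1]$.

Such a function satisfies a nontrivial equation $\sum_{k=0}^Ne^{kt}p_k(F)=0$, with
$\deg p_k\le N=d^{O(1)}$. Let $\|\cdot\|$ be the supremum norm on $[-1,1]$. Put
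in $S$ the finite ends of $J$ and the points at which two nonzero terms
$e^{kt}\|p_k\|$ are equal. Add $d^{O(1)}$ points so that, between consecutive
points of $S$, the function $F$ is $C^2$ and its first two derivatives have
constant sign.

Let $\tau=\dist(t_0,S)\ge2$. On $[t_0-1,t_0+1]$ one term $e^{kt}\|p_k\|$ exceeds
all the others by a factor $e^{\tau-1}$. Hence
$|p_k(F)|\le Ne^{1-\tau}\|p_k\|$ there. By the Remez inequality, the image of
this interval under $F$ has length at most $8(Ne^{1-\tau})^{1/N}$. Since
$|dF/dt|$ is monotone, the same number bounds it at $t_0$. This is much smaller
than $\tau^{-11}$ once $\tau$ exceeds a fixed power of $d$.
\end{proof}

\begin{lemma}\label{saframe}
There are an absolute constant $B_0\ge1$ and a nonempty set $S$ of at most
$d^{B_0}$ reals with the following property. If $\tau=\dist(j,S)\ge d^{B_0}$,
then the part $|t-j|\le\tau/2$ of the cylinder is covered by a frame with at most
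$\tau$ bands, in which $A\lesssim1$ and
\[
 |v|+|Yv|+|Y\psi|+|Y\sqrt A|\le\tau^{-10}.
\]
\end{lemma}

\begin{proof}
The functions $\cos\varphi$, $\sin\varphi$, $\cos\psi$, $\sin\psi$ are
semialgebraic on the plane. Discard $d^{O(1)}$ values of $t$, including those of
the zeros of $X$. Cut the rest of the cylinder into $d^{O(1)}$ bands with
analytic boundaries, on each of which a fixed one of these four functions has the
largest $\varphi$-derivative in absolute value. This function is strictly
monotone in $\varphi$. Normalize it affinely, for each $t$, to a parameter
$u\in(0,1)$. Then $|\partial_u\varphi|+|\partial_u\psi|\lesssim1$.

Let $H=|\partial_u\varphi|^{1/2}$. Cut again so that $\partial_uH$ and
$\partial_u^2H$ have constant signs, and renormalize $u$. Reversing $u$ if
necessary, we may assume that $|\partial_uH|$ is nonincreasing. Then
$u|\partial_uH|\le\sup H\lesssim1$. Put $u=\sigma^3$. The function
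$\sqrt A=\sqrt3\,\sigma H$ is now bounded, with bounded $\sigma$-derivative.

Apply Lemma \ref{thalweg} on each band to $\sqrt A$ and to the four functions
above. This bounds $v$, $Y\psi$ and $Y\sqrt A$ outside a neighbourhood of radius
$d^{O(1)}$ of $d^{O(1)}$ points. On the remaining intervals, $v$ and
$\partial_\sigma v=\pm2\sqrt A\;Y\sqrt A$ are bounded. Thus $v$ converges
uniformly as $\sigma\to0$ or $1$, necessarily to the slope of the boundary, and
we have a frame. A second application of Lemma \ref{thalweg}, to $v$, bounds
$Yv$. Collect all the exceptional points in $S$ and take $B_0$ large.
\end{proof}

\begin{lemma}\label{deep}
If $\tau=\dist(j,S)\ge d^{B_0}$, then $M_j\lesssim V_j+\tau^{-2}$.
\end{lemma}

\begin{proof}
Use the frame of Lemma \ref{saframe}, with $\varepsilon=\tau^{-10}$. For each $t$
we have $\int_0^{2\pi}|v_\varphi|\,d\varphi\lesssim\tau^{-9}$. By Lemma
\ref{frame}(ii), it suffices to prove $|q|\lesssim\tau^{-2}$ for
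$j\le t\le j+1$.

From such a point with $|q|>2\varepsilon$, follow the cycle backwards. Stop as
soon as $|q|=2\varepsilon$, or the length reaches $\tau^2$, or $|t-j|=\tau/2$.
The lifted arc meets $O(\tau^3)$ bands, so $E\lesssim\tau^{-17}$. Lemma
\ref{frame}(i) settles the first two cases, since $G\gtrsim\tau^2$ in the second.

In the third case the length $\ell$ lies between $\tau/3$ and $\tau^2$. The arc
is simple, because it ends at its first exit. We claim that $\int|g|\,ds\le30$.
The Cauchy--Schwarz inequality will then give $G\ge\ell^2/30$, which completes
the proof.

Along a leaf, $A$ varies by $O(\tau^{-9})$. So one full turn of the arc across
the leaves contributes $2\pi+O(\tau^{-8})\le7$ to
$\int|g|\,ds=\int A\,|d\sigma|$. If the claim fails, the arc meets every leaf at
least twice. It also has a point, inside a band, at which $|g|\ge\tau^{-2}$.
Let $\theta$ be the parameter of the cycle. Up to sign,
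$g=v\cos(\psi+\theta)-\sin(\psi+\theta)$. With $\theta$ fixed, this expression
varies by $O(\tau^{-9})$ along the leaf through that point. So this leaf is
transversal to $X_\theta$. But a periodic orbit in the plane meets a transversal
arc at most once, a contradiction.
\end{proof}

\subsection{Summing over the scales}

\begin{proposition}\label{annulus}
Let $I$ be an interval of integers. The cycles surrounding $p$ on which
$t\in\bigcup_{j\in I}[j,j+1]$ have mass
\[
 O\Big(dL^6+L^4\sum_{j\in I}\mu_j\Big).
\]
\end{proposition}

\begin{proof}
We may assume that $I$ is finite, and we estimate (\ref{mass}). Take $T$ from
Lemma \ref{large} with $B=2B_0$. The terms $V_j$ contribute $O(d)$ in all, and we
leave them aside.

For the $O(\#T)$ indices with $\dist(j,T)<100$, Lemma \ref{small} gives a total of
$O(L^3(\#T+\sum\mu_j))$. For the indices with $\dist(j,S)\ge d^{B_0}$, Lemma
\ref{deep} gives a total of $O(d^{-B_0}\#S)=O(1)$. At most $3d^B$ indices remain.
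The sum of $1/\dist(j,T)$ over them is $O(L\,\#T)$, so Lemma \ref{large} gives a
total of $O(L^4\#T)$.
\end{proof}

Taking $I=\Z$ and using $\sum_j\mu_j\lesssim d^2$, we obtain:

\begin{theorem}\label{nest}
Let $X$ be a polynomial vector field of degree at most $d$, where $d\ge3$, and
let $p\in\R^2$. The mean over $\theta$ of the number of periodic orbits of
$X_\theta$ which surround $p$ is $O(d^2\log^4d)$.
\end{theorem}

The exponent $2$ cannot be lowered.

\begin{proposition}\label{lower}
For every $m\ge1$ there is a field $X$ of degree at most $6m+1$, vanishing only at
the origin, such that $X_\theta$ has at least $m^2$ periodic orbits for every
$\theta\in[1/20,3/20]$.
\end{proposition}

\begin{proof}
Let $\Lambda=10^4m^2$, and put $a_i=\Lambda^{-i}$ and $b_j=\Lambda^{mj}$ for
$1\le i,j\le m$. For $\delta>0$ set
\[
 w=20\,\sum_{i=1}^m\frac{\delta x^2}{(y-a_ix)^2+\delta x^2}\cdot
 \sum_{j=1}^m\frac{b_j^2y^2}{(y^2+b_j^2)^2}.
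\]
Let $H$ be the product of the $2m$ denominators, and let
$X=H\cdot\big((1-w)(-y,x)+w\,(x,y)\big)$. This is a polynomial field of degree at
most $6m+1$ which vanishes only at the origin. Measure angles clockwise from
$(-y,x)$. The angle $\omega$ of $X$ lies in $[0,3\pi/4)$ and increases with $w$.
The angle of $X_\theta$ is $\omega-\theta$.

Fix $i,j$ and put $k=i+mj$; these $m^2$ integers are distinct. The radial segment
$y=a_ix$, $b_j\le y\le eb_j$ lies between the radii $\Lambda^k$ and
$4\Lambda^k$. On it $w\ge2$, so that $\omega-\theta>\pi/2$. Join its outer end to
its inner end by one counterclockwise turn of a logarithmic spiral. The angle of
this spiral is $-\arctan(1/(2\pi))<-3/20$. Hence $X_\theta$ crosses the resulting
closed curve outwards everywhere.

Now consider the circle of radius $\Lambda^{k+1/2}$. Where it meets one of the
lines $y=a_{i'}x$, the second sum in $w$ is at most $2m/\Lambda$. The first sum is
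at most $m$, and it tends to $0$ with $\delta$, uniformly away from these lines.
For small $\delta$ we thus have $w<1/100$ on all these circles, and $X_\theta$
crosses them inwards. The Poincar\'e--Bendixson theorem gives a periodic orbit
between each closed curve and the next circle.
\end{proof}

\section{Limit cycles in the whole plane}

Applying Theorem \ref{nest} at every zero would count the measure $\mu$ up to
$d^2$ times. We avoid this by using annuli whose complex neighbourhoods have
bounded overlap. In this section distances are Euclidean. The cycles which are
not confined to one of the annuli are handled by the following lemma.

\begin{lemma}\label{crude}
The cycles of diameter at least $cR$ which meet a given disc of radius $R$ have
mass $O(d)$.
\end{lemma}

\begin{proof}
Each has length $\gtrsim R$ in the doubled disc. Apply Lemma \ref{weight} in the
coordinates $(x,y)$, with a cutoff equal to $1$ on that disc and supported in the
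tripled one. By (\ref{line}), applied to horizontal and vertical lines, the
right-hand side is $O(dR)$. The coarea formula gives the result.
\end{proof}

Order the zeros $p_1,\dots,p_n$ so that each is as far as possible from its
predecessors, as in \cite{Go}. Let $R_i$ be this distance, with $R_1=\infty$, and
put $Z_j=\{p_i:R_i>e^j\}$. Then $Z_{j+1}\subset Z_j$, distinct points of $Z_j$ are
more than $e^j$ apart, and every zero is within $e^j$ of $Z_j$. A pair $(p,j)$
with $p\in Z_j$ is \emph{active} if some zero $z$ satisfies
$e^{j-20}\le|z-p|\le e^{j+20}$, and \emph{inactive} otherwise.

\begin{lemma}\label{pairs}
There are $O(n)$ active pairs. As $(p,j)$ ranges over the inactive pairs, the
shells $\{w\in\C^2:e^{j-4}\le|w-p|\le e^{j+8}\}$ have bounded overlap.
\end{lemma}

\begin{proof}
Let $(p,j)$ be active, with $z$ as above. Choose $z'\in Z_{j-21}$ within
$e^{j-21}$ of $z$. Then $z'\ne p$, and the later of these two points, say $p_i$,
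satisfies $e^{j-21}<R_i\le e^{j+21}$ and $|p_i-p|\le e^{j+21}$. Given $i$, this
leaves $O(1)$ choices for $j$, and then $O(1)$ choices for $p\in Z_j$.

Suppose that $w$ lies in the shells of the inactive pairs $(p,j)$ and $(p',j')$,
with $j'\le j$. Then $|p-p'|\le2e^{j+8}$, and so $|p-p'|<e^{j-20}$. Hence
$|w-p'|\ge e^{j-5}$ and $j'\ge j-13$. Both $p$ and $p'$ belong to $Z_{j'}$, so
$p=p'$. Thus $w$ lies in at most $14$ shells.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a polynomial vector field of degree at most $d$, where $d\ge3$, with
coprime components and $n$ real zeros. Then
\[
 \frac1\pi\int_0^\pi N(X_\theta)\,d\theta\lesssim d^2\log^4d+n\,d\log^6d .
\]
For every polynomial vector field of degree at most $d$, this mean is
$O(d^3\log^6d)$.
\end{theorem}

\begin{proof}
A cycle $\gamma$ surrounds some zero $z$. Let $J$ be the set of integers $j$ for
which some $x\in\gamma$ satisfies $e^{j+2}\le|x-z|<e^{j+3}$. It is an interval.
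For $j\in J$ choose $p(j)\in Z_j$ within $e^j$ of $z$. The corresponding points
$x$ satisfy $e^{j+1}\le|x-p(j)|\le e^{j+4}$, and $\gamma$ has diameter at least
$e^{j+2}$. By Lemmas \ref{crude} and \ref{pairs}, the cycles for which some pair
$(p(j),j)$ is active have mass $O(nd)$.

Suppose that all these pairs are inactive. Then $|p(j)-z|<e^{j-20}$. If $j$ and
$j+1$ belong to $J$, the separation of $Z_j$ forces $p(j)=p(j+1)$. So $p(j)$ is a
single point $p$. It is surrounded by $\gamma$, since $|p-z|<\dist(z,\gamma)$.

For each zero $p$, divide the $j$ for which $(p,j)$ is inactive into maximal
intervals. There are $O(n)$ intervals in all, and $J$ lies in one of them, say
$J'$. The cycle $\gamma$ is then counted by Proposition \ref{annulus} with centre
$p$ and $I=J'+\{1,2,3\}$. Add these $O(n)$ estimates. By Lemma \ref{pairs}, the
numbers $\mu_j$ which occur have sum $O(\mu(\cC))=O(d^2)$. This proves the first
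assertion. The second follows on removing a common factor, since then $n\le d^2$.
\end{proof}

By Fubini's theorem, $\mathbb E\,N(X)=O(d^3\log^6d)$ for every random field of
degree at most $d$ such that $X_\theta$ has the same law as $X$ for all $\theta$.
This includes the case where $P$ and $Q$ are independent copies of a centred
Gaussian polynomial, with any covariance.

\section{Questions}

For $n=O(d)$, Theorem \ref{main} and Proposition \ref{lower} agree up to
logarithms. Without a restriction on $n$, they only place the optimal exponent
between $2$ and $3$. The term $nd$ arises because we allow the direction of $X$
to oscillate $d$ times near every zero. Can the cycles around $d^2$ different
zeros all take advantage of so many oscillations, or is the mean always at most
$d^{2+o(1)}$?
\par\medskip

We have not tried to minimize the powers of $\log d$. They come from
(\ref{bands}), from (\ref{bloch}), and from the range of scales in which Lemma
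\ref{large} is used. Is the mean number of limit cycles around one point
$O(d^2)$?

\end{document}
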